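\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{observation}{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\side}{\mathrm{side}}

\begin{document}

\title{Random insertion for the Euclidean traveling salesman problem\\
has approximation ratio $(\log n)^{1/2+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Random insertion builds a traveling salesman tour by taking the points in random order and placing each one where it lengthens the tour least. Its worst-case expected approximation ratio has been open even in the plane, where the known bounds are $O(\log n)$, from 1977, and $\Omega(\log\log n/\log\log\log n)$, from 1994. We determine the ratio up to a factor $O((\log\log n)^2)$. It is $O(\sqrt{\log n}\,\log\log n)$ in every fixed dimension, and $\Omega(\sqrt{\log n}/\log\log n)$ already in the plane. The intermediate tours depend on the insertion order, so backwards analysis does not apply to them. Our analysis resembles an approach that Junginger and Papadopoulou developed for order-dependent Voronoi-like diagrams. The order-dependent part of the cost is charged to distinct folds of the tour, and the rest is summed over groups of permutations.

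\paragraph{Keywords:} traveling salesman problem; random insertion; randomized incremental construction; approximation ratio; backwards analysis; Jones' $\beta$-numbers.
\end{abstract}

\section{Introduction}\label{sec:intro}

Insertion heuristics are among the oldest methods for the traveling salesman problem. They keep a tour through a subset of the $n$ input points and add the other points one by one, each at its cheapest position. The heuristics differ only in the order of the points. \emph{Random insertion} uses a uniformly random order. It is simple and gives good tours in practice; see, e.g., Bentley~\cite{Bentley}.

Rosenkrantz, Stearns and Lewis~\cite{RSL} proved that every order gives a tour within a factor $\lceil\log n\rceil+1$ of the optimum. Bafna, Kalyanasundaram and Pruhs~\cite{BKP} and Azar~\cite{Azar} found planar instances and orders with ratio $\Omega(\log n/\log\log n)$. For random insertion, Azar~\cite{Azar} proved a lower bound of $\Omega(\log\log n/\log\log\log n)$ in the plane. Tight Euclidean bounds have since been found for other classic heuristics, such as the greedy algorithm~\cite{BH} and 2-Opt~\cite{BroH}, and insertion has been analyzed on random metrics~\cite{BEMR}. To our knowledge, however, neither bound for random insertion has been improved, and the gap between them is exponential.

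In this paper we close this gap in Euclidean space, up to powers of $\log\log n$.

\paragraph{Order-dependent incremental constructions.}
Random insertion is a randomized incremental construction. The usual tool for such algorithms is backwards analysis~\cite{Chew,Seidel}, which needs the structure after $i$ steps to depend only on the set of inserted objects. An insertion tour also depends on their order.

Junginger and Papadopoulou~\cite{JP} faced this obstacle when deleting a site from an abstract Voronoi diagram. They form groups of $i$ permutations by moving each element in turn to the end. They bound the last step of each permutation by two terms. One is read from a structure common to the whole group. The other counts order-dependent features, which are charged to distinct sources.

Our analysis has a similar shape. Our common structure is the greedy spanner of the inserted set. Our order-dependent features are the \emph{exposed} points, which fall in a straight part of the input where the tour offers no suitable edge; we charge them to distinct folds of the tour. There is one important difference. The diagrams of a group in~\cite{JP} differ in a controlled way, whereas we have no such control over the tours of a group. We therefore bound the order-dependent term first, along a single run. What remains for the groups is then close to classic backwards analysis.

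\paragraph{Our results.}
For every fixed $d$ and every set of $n$ points in $\R^d$, the expected length of the random insertion tour is
\[O\big(\sqrt{\log n}\,\log\log n\big)\cdot\opt\]
(Theorem~\ref{thm:upper}). There are sets of $n$ points in the plane for which it is
\[\Omega\big(\sqrt{\log n}/\log\log n\big)\cdot\opt\]
(Theorem~\ref{thm:lower}). Both bounds hold however ties are broken. In particular, a random order is provably better than the worst order in the plane.

The square root has a simple explanation. Suppose the input deviates from a tour edge by a small angle $\theta$. This lengthens the optimal tour by a fraction of about $\theta^2$. The heuristic can be led to traverse this stretch once more, but only by about $\theta^{-2}$ small steps that arrive in the right order. The gap around a typical location is subdivided only $O(\log n)$ times under a random order. Thus $K$ extra traversals, with $\theta^2=1/K$, need $K^2\lesssim\log n$.

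We measure the angles by Jones' $\beta$-numbers~\cite{Jones,Oki}. A kinship between Jones' theory and insertion heuristics was noted in~\cite{GLM}. The lower bound builds on the rows of increasing density of~\cite{Azar,BKP}, and on Azar's use of repeated points to impose an order.

\section{Preliminaries}\label{sec:prelim}

Let $P$ be a set of $n$ points in $\R^d$. Constants in asymptotic notation may depend on $d$, and logarithms are binary. Until Section~\ref{sec:lower} we scale $P$ so that an optimal tour, viewed as a closed polygonal curve $\Gamma$, has length $1$.

Fix an order $(p_1,\dots,p_n)$ of $P$. The \emph{predecessors} of $p_i$ are $p_1,\dots,p_{i-1}$. The tour $T_1$ is a loop at $p_1$. The tour $T_i$ is obtained by inserting $z=p_i$ into an edge $uv$ of $T_{i-1}$ that minimizes
\[c(z;uv)=|uz|+|zv|-|uv|.\]
Let $c(z)$ be this minimum, and let $L=\sum_z c(z)$ be the length of $T_n$.

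An edge $uv$ of $T_i$ is gradually refined into a subpath of $T_n$ from $u$ to $v$, which we call its \emph{trace}. The trace is at least as long as the edge, and its interior vertices come after $p_i$. Any two traces are nested or edge-disjoint.

For $z\ne p_1$, let $q(z)$ be the nearest predecessor of $z$, and let $\delta(z)=|z\,q(z)|$. Ties between nearest points are resolved by a fixed numbering of $P$. We say that $z$ has \emph{scale} $k$ if $2^k\le\delta(z)<2^{k+1}$. The following facts underlie the classic bound of~\cite{RSL}.

\begin{observation}\label{obs:basic}
We have $c(z)\le2\delta(z)$. Points of scale $k$ are at distance at least $2^k$ from each other, and their values $\delta$ sum to at most $2$. The values $\delta(z)<1/n$ sum to at most $1$. Hence $L=O(\log n)$.
\end{observation}

We use two published results. For a dyadic cube $Q$, let $3Q$ be the concentric cube of three times the side length. Let $\beta(Q)$ be the least number such that $\Gamma\cap3Q$ lies within distance $\beta(Q)\,\side(Q)$ of a line.

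\begin{theorem}[Jones~\cite{Jones}, Okikiolu~\cite{Oki}; see also~\cite{BM}]\label{thm:jones}
For a connected set $\Gamma\subset\R^d$ of length $1$, we have $\sum_Q\beta(Q)^2\,\side(Q)=O(1)$, where $Q$ ranges over all dyadic cubes.
\end{theorem}

The \emph{greedy $(1+\varepsilon)$-spanner} of a point set scans all pairs $xy$ by non-decreasing length. It adds the edge $xy$ unless it already contains an $x$--$y$ path of length at most $(1+\varepsilon)|xy|$.

\begin{theorem}[\cite{NS,BLW}]\label{thm:spanner}
For fixed $\varepsilon\in(0,1)$, the greedy $(1+\varepsilon)$-spanner of a finite set $S\subset\R^d$ has total length $O(1)$ times that of a minimum spanning tree of $S$.
\end{theorem}

\section{Problem formulation, definitions and properties}\label{sec:defs}

In this section and the next, the insertion order is arbitrary. Let $\mu\ge100$ be a constant depending only on $d$, to be fixed in Section~\ref{sec:proof}. Set
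\[M=\mu^2,\qquad N=\lceil\log n\rceil,\qquad B=N^2,\qquad A=N^{2d+4}.\]
We may assume that $n$ is large enough that $MB\le A/2$.

\begin{definition}\label{def:window}
The \emph{window} of $z$ is $W(z)=\{x\in P:\delta(z)\le|zx|\le A\delta(z)\}$. The \emph{spread} $\omega(z)\in[0,\pi/2]$ is the largest angle between two lines $zx$ and $zy$ with $x,y\in W(z)$. The point $z$ is \emph{straight} if $\omega(z)\le1/100$.
\end{definition}

Every predecessor within distance $A\delta(z)$ of $z$ belongs to $W(z)$. The window of a straight point splits into two \emph{sides}. Two points on the same side subtend an angle of at most $\omega(z)$ at $z$, and two points on different sides subtend at least $\pi-\omega(z)$. The \emph{near side} contains $q(z)$. The other one, which may be empty, is the \emph{far side}.

\begin{definition}\label{def:regular}
Let $z$ be straight, with $1/n\le\delta(z)\le1/A$. It is \emph{regular} if it has a predecessor on its far side within distance $B\delta(z)$, and \emph{one-sided} otherwise. For a regular point, $b(z)$ is the nearest such predecessor, and $g(z)=|z\,b(z)|$ is its \emph{gap}.
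\end{definition}

So far, everything depends only on $z$ and on the \emph{set} of its predecessors. The next notions depend on their order. Define \emph{checkpoints} by $t_0=1$ and $t_{j+1}=t_j+\lceil t_j/N\rceil$. There are $O(N^2)$ checkpoints up to $n$. The \emph{horizon} $h(z)$ of $z=p_i$ is the last checkpoint smaller than $i$. Note that
\begin{equation}\label{eq:horizon}
i-1-h(z)<(i-1)/N.
\end{equation}

\begin{definition}\label{def:types}
A regular point $z=p_i$ is
\begin{enumerate}[(a)]\itemsep=0pt
\item \emph{late}, if $q(z)$ or $b(z)$ is not among the first $h(z)$ points;
\item \emph{disturbed}, if some edge of $T_{h(z)}$ has an endpoint within distance $Mg(z)$ of $z$ and a trace of length at least $A\delta(z)/2$;
\item \emph{covered}, if some edge of $T_{i-1}$ joins the two sides of $W(z)$ and has an endpoint within distance $Mg(z)$ of $z$;
\item \emph{exposed}, if it is none of the above.
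\end{enumerate}
\end{definition}

\subsection{Properties of covered and disturbed points}

\begin{lemma}\label{lem:covered}
If $z$ is covered, then $c(z)\le\sqrt{M\,\delta(z)\,\omega(z)^2\,g(z)}$.
\end{lemma}

\begin{proof}
Let $uv$ be the edge of Definition~\ref{def:types}(c), with $|zu|\le Mg(z)$. Projecting onto the line $zv$ gives $|uv|\ge|zv|+|zu|\cos\omega(z)$. Thus $c(z)\le|zu|(1-\cos\omega(z))\le Mg(z)\omega(z)^2/2$. Take the geometric mean of this bound and $2\delta(z)$.
\end{proof}

The next lemma says that the spreads are small on average.

\begin{lemma}\label{lem:spread}
$\sum_{z}\delta(z)\,\omega(z)^2=O((\log\log n)^2)$.
\end{lemma}

\begin{proof}
Let $z$ have scale $k$. Let $Q_j(z)$ be the dyadic cube of side $2^{k+j}$ that contains $z$, and put
\[\beta_j(z)=\beta(Q_j(z)),\qquad \sigma_m(z)=4\pi\sum_{j=1}^m\beta_j(z).\]
The part of $\Gamma$ within distance $2^{k+j}$ of $z$ lies within distance $2\beta_j(z)2^{k+j}$ of a line through $z$. So if $x\in\Gamma$ and $2^{k+j-1}\le|zx|\le2^{k+j}$, the line $zx$ makes an angle of at most $2\pi\beta_j(z)$ with that line. Since $\Gamma$ is connected, between any two of its points it meets all the intermediate spheres around $z$. Chaining through these spheres gives:
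\begin{quote}
$(*)$ If $x,y\in\Gamma$ have distances from $z$ in $[2^k,2^{k+m}]$, where $m\ge1$, then the lines $zx$ and $zy$ make an angle of at most $\sigma_m(z)$.
\end{quote}

Let $m^*=\lceil\log A\rceil+1$, and let $m(z)$ be the largest $m\in\{1,\dots,m^*\}$ with $\sigma_{m-1}(z)\le1/10$. If $m(z)=m^*$, then $\omega(z)\le\sigma_{m(z)}(z)$ by $(*)$. Otherwise, $\omega(z)\le\pi/2\le16\,\sigma_{m(z)}(z)$. By the Cauchy--Schwarz inequality,
\[\omega(z)^2=O(m^*)\sum_{j=1}^{m(z)}\beta_j(z)^2.\]

Fix $k$, $j$ and a dyadic cube $Q$ of side $2^{k+j}$. Consider the points $z\in Q$ of scale $k$ with $m(z)\ge j$. Split $Q$ into $O(1)$ parts of diameter less than $2^{k+j-1}$. Within one part, the points are at distance at least $2^k$ from each other. By $(*)$, each sees the others along lines that differ by at most $1/10$. Hence any two connecting lines differ by at most $1/5$, and the projections of the points onto one such line are $2^{k-1}$ apart. So $Q$ contains $O(2^j)$ of these points, and their values $\delta$ sum to $O(\side(Q))$.

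Each cube arises for at most $m^*$ pairs $(k,j)$. The sum in the lemma is therefore $O((m^*)^2)\sum_Q\beta(Q)^2\side(Q)$, and Theorem~\ref{thm:jones} applies.
\end{proof}

\begin{lemma}\label{lem:disturbed}
The values $\delta$ of the disturbed points sum to $O(1)$.
\end{lemma}

\begin{proof}
Fix a checkpoint $t$ and a scale $k$. The traces of the edges of $T_t$ partition $T_n$, so at most $2^{1-k}L/A$ of them have length at least $A2^{k-1}$. A disturbed point with horizon $t$ and scale $k$ lies within distance $MB2^{k+1}$ of an endpoint of such a trace. By Observation~\ref{obs:basic}, there are $O(B^d)$ such points for each endpoint. They contribute $O(LB^d/A)$ in total. There are $O(N^2)$ checkpoints and $O(N)$ scales of regular points, and $L=O(N)$. The sum is thus $O(N^4B^d/A)=O(1)$.
\end{proof}

\section{The cost of exposed points}\label{sec:exposed}

An exposed point may cost as much as $2\delta(z)$ even where $P$ is perfectly straight. The following theorem shows that such points account for at most half of the tour. We defer its proof to Section~\ref{sec:proof}.

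\begin{theorem}\label{thm:exposed}
If the constant $\mu$ is large enough, then for every insertion order the values $\delta$ of the exposed points sum to at most $L/4$.
\end{theorem}

This bounds $L$ by quantities that no longer refer to the tours.

\begin{corollary}\label{cor:det}
Let $X$ be the sum of $g(z)$ over the regular points, and let $Y$ be the sum of $\delta(z)$ over the one-sided and the late points. For every insertion order,
\[L=O\big((\log\log n)^2+Y+\sqrt X\,\log\log n\big).\]
\end{corollary}

\begin{proof}
For all but the covered points we use $c(z)\le2\delta(z)$. Points with $\delta(z)<1/n$ or $\delta(z)>1/A$ cost $O(\log A)$ by Observation~\ref{obs:basic}. Points that are not straight cost $O((\log\log n)^2)$ by Lemma~\ref{lem:spread}. One-sided and late points cost at most $2Y$, and disturbed points cost $O(1)$. Covered points cost $O(\sqrt X\log\log n)$ by Lemmas~\ref{lem:covered} and~\ref{lem:spread} and the Cauchy--Schwarz inequality. The remaining points are exposed and cost at most $L/2$, which we subtract from both sides.
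\end{proof}

\subsection{Proving Theorem~\ref{thm:exposed}}\label{sec:proof}

Around an exposed point, the tour approaches from both sides and turns back. We show that either these folds were created nearby, or their tips have recently advanced a long way. In both cases the tour has gained much more length than the exposed point costs. In this subsection, hidden constants do not depend on $\mu$.

Choose $O(1)$ unit vectors such that every direction is within angle $1/100$ of one of them. Assign to each exposed point $z$ such a vector for the direction from $z$ to $b(z)$. We fix one vector $e$ and consider only the exposed points assigned to it. Call $f(x)=\langle e,x\rangle$ the \emph{height} of $x$; the words \emph{above} and \emph{below} refer to heights. The far side of $W(z)$ is above $z$, the near side is below $z$, and
\begin{equation}\label{eq:cone}
|f(x)-f(z)|\ge|zx|/2\qquad\text{for all }x\in W(z).
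\end{equation}

Let $r=r(z)$ be the power of two with $r\le g(z)<2r$. A predecessor of $z$ within distance $Mr$ is called \emph{local} to $z$. Local points belong to $W(z)$, since $Mr\le MB\delta(z)\le A\delta(z)/2$.

For each power of two $r$, take a cubical grid whose cells have diameter $r/2$. A \emph{bin} consists of the exposed points with $r(z)=r$ in one cell.

\begin{lemma}\label{lem:bin}
The values $\delta$ in a bin sum to at most $4r$.
\end{lemma}

\begin{proof}
Let $z$ precede $z'$ in the bin. Then $|zz'|<r\le g(z')$, so $z$ is on the near side of $z'$. By~\eqref{eq:cone}, $f(z')-f(z)\ge\delta(z')/2$. Summing over consecutive points bounds the contribution of all points but the first by $2r$. The first has $\delta\le g<2r$.
\end{proof}

Let $Z$ contain one point from each non-empty bin. Our goal is to bound $\sum_{z\in Z}r(z)$.

\begin{observation}\label{obs:packing}
Let $z\in Z$, $r=r(z)$ and $1\le s\le M/2$. There are $O(s)$ points $z'\in Z$ with $r(z')=r$ and $|zz'|\le sr$.
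\end{observation}

Indeed, of any two such points the earlier is local to the later. By~\eqref{eq:cone}, those whose heights lie in an interval of length $r$ form a set of diameter at most $2r$, which meets $O(1)$ cells.

We now show that the tour folds back near an exposed point.

\begin{lemma}\label{lem:fold}
Let $z=p_i\in Z$. Let $y$ be local to $z$, below $z$, and among the first $h(z)$ points. Walk along $T_{i-1}$ from $y$, in either direction. The walk reaches a first vertex $u$ that is not local to $z$. All vertices up to $u$ are below $z$, and $f(u)<f(z)-Mr(z)/2$. The symmetric statement holds if $y$ is above $z$.
\end{lemma}

\begin{proof}
Let $ww'$ be an edge of the walk such that all vertices up to $w$ are local to $z$ and below $z$. This edge arose from an edge of $T_{h(z)}$. As $y$ is a vertex of $T_{h(z)}$, that edge has an endpoint on the walk between $y$ and $w$, which is local. Since $z$ is not disturbed, $|ww'|<A\delta(z)/2$, so $w'\in W(z)$. Since $z$ is not covered, $w'$ is below $z$.

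The tour contains $b(z)$, which is above $z$. Thus the walk must reach a vertex $u\in W(z)$ that is not local, and~\eqref{eq:cone} bounds its height. In the symmetric case, use $q(z)$ in place of $b(z)$.
\end{proof}

Next we follow how the predecessors close in on $z\in Z$. Write $r=r(z)$ and $\lambda=\mu r$. For $t\le h(z)$, consider the points among $p_1,\dots,p_t$ that are local to $z$. Let $\rho_t(z)$ be the height of the lowest one above $z$ minus the height of the highest one below $z$. It is $\infty$ if one of the two does not exist. The sequence $\rho_t(z)$ is non-increasing. By~\eqref{eq:cone}, and since $z$ is not late,
\begin{equation}\label{eq:width}
r/2\le\rho_{h(z)}(z)<4r.
\end{equation}

\begin{definition}\label{def:guard}
A point $y=p_t$, with $t\le h(z)$, is a \emph{guard} of $z$ if $\rho_t(z)<\rho_{t-1}(z)$ and $\rho_t(z)\le\lambda$. Its \emph{advance} is $\Delta(y,z)=\min\{\lambda,\ \rho_{t-1}(z)-\rho_t(z)\}$.

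A guard below $z$ is \emph{sharp} if both its neighbors in $T_t$ have height at most $f(y)-\Delta(y,z)$. A guard above $z$ is \emph{sharp} if both have height at least $f(y)+\Delta(y,z)$.
\end{definition}

The following facts are immediate from the definition, \eqref{eq:cone} and~\eqref{eq:width}.

\begin{observation}\label{obs:guard}
\begin{enumerate}[(a)]\itemsep=0pt
\item The advances of the guards of $z$ sum to at least $\lambda-4r\ge\lambda/2$.
\item Every guard $y$ satisfies $|f(y)-f(z)|\le\lambda$ and $|yz|\le2\lambda$.
\item Let $y$ be a guard below $z$. Every local point below $z$ that precedes $y$ has height at most $f(y)-\Delta(y,z)$.
\end{enumerate}
\end{observation}

Let $Z_1$ consist of the points of $Z$ that have a guard that is not sharp, and let $Z_2=Z\setminus Z_1$. The \emph{variation} of a tour is the sum of $|f(u)-f(v)|$ over its edges $uv$. It never decreases under insertion, and it is at most $L$.

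A \emph{valley of depth $D$} is a subpath of $T_n$ both of whose endpoints are higher, by at least $D$, than one of its vertices. Let $\nu(D)$ be the maximum number of edge-disjoint valleys of depth $D$. We need a standard fact about functions of bounded variation.

\begin{lemma}\label{lem:valleys}
For every $D>0$, we have $\sum_{j\in\mathbb Z}2^jD\,\nu(2^jD)\le L$.
\end{lemma}

\begin{proof}
Break ties in height consistently. For a vertex $x$, let $D_x$ be the largest depth of a valley whose lowest vertex is $x$, or $0$ if there is none. If $f(x)<\ell<f(x)+D_x$, then $x$ is the lowest vertex in its component of $\{f<\ell\}$ on the closed curve $T_n$. So the number of such $x$ is at most half the number of times that $T_n$ crosses height $\ell$. Integrating over $\ell$ gives $\sum_xD_x\le L/2$. Edge-disjoint valleys have distinct lowest vertices. Hence each $x$ contributes at most $\sum_{j:\,2^jD\le D_x}2^jD\le2D_x$ to the sum.
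\end{proof}

\begin{lemma}\label{lem:Z1}
$\sum_{z\in Z_1}r(z)=O(L/\mu)$.
\end{lemma}

\begin{proof}
Orient $T_n$, and with it all earlier tours. For each $z\in Z_1$, fix a guard $y$ that is not sharp and a neighbor $v$ that violates the condition. There are four symmetric cases. We treat the points for which $y$ is below $z$ and $v$ is the successor of $y$ when $y$ is inserted.

Fix $r$, and put $\lambda=\mu r$ and $D=Mr/4$. By Observation~\ref{obs:packing}, we can select a fraction $\Omega(1/\mu)$ of these points with $r(z)=r$ so that their pairwise distances exceed $6\lambda$. Let $U$ be the selected set. We show that $|U|\le2\nu(D)$. By Lemma~\ref{lem:valleys}, the lemma then follows from
\[\sum_r r\cdot O(\mu)\,\nu(Mr/4)=O(\mu L/M).\]

For $z\in U$, let $I(z)$ be the trace of the edge $yv$. We have
\begin{equation}\label{eq:yv}
f(y)\ge f(z)-\lambda,\qquad f(v)>f(y)-\Delta(y,z)\ge f(z)-2\lambda.
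\end{equation}
By Observation~\ref{obs:guard}(c), $v$ is not a local point below $z$. Walk forward from $y$ as in Lemma~\ref{lem:fold}, and let $u$ be the last vertex of the walk. Then
\begin{equation}\label{eq:u}
f(u)<f(z)-Mr/2\le f(z)-3\lambda-D.
\end{equation}
So $v$ is not on the walk, and $u$ is an interior vertex of $I(z)$. In particular, $I(z)$ is a valley of depth $D$.

Different points of $U$ have different guards $y$, by Observation~\ref{obs:guard}(b). The traces $I(z)$ therefore form a forest under inclusion, with $|U|$ nodes. Suppose that $I(z)$ has exactly one child $I(z')$, with endpoints $y',v'$. Then $y'$ is interior to $I(z)$, so $y$ precedes $y'$. We claim that one of the subpaths $[y,y']$ and $[v',v]$ of $I(z)$ is a valley of depth $D$.
\begin{enumerate}
\item Suppose $f(y)>f(z')$. Apply Lemma~\ref{lem:fold} to $z'$, walking backward from $y'$. The point $y$ is a vertex of that tour and is above $z'$, so the walk ends before it reaches $y$. Its last vertex has height less than $f(z')-Mr/2$. Both $y$ and $y'$ have height at least $f(z')-\lambda$. Thus $[y,y']$ is a valley of depth $D$.

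\item Suppose $f(y)\le f(z')$. Applying~\eqref{eq:yv} to both $z$ and $z'$ gives $f(y')\ge f(z)-2\lambda$ and $f(v')>f(z)-3\lambda$. By~\eqref{eq:u}, each of $y,y',v',v$ is higher than $u$ by at least $D$. The claim follows unless $u$ is interior to $I(z')$.

In that case $y'$ precedes $u$, so $y'$ lies on the walk from $y$ to $u$. Hence $y'$ is local to $z$ and below $z$. By~\eqref{eq:cone}, $|zy'|\le4\lambda$. Then $|zz'|\le6\lambda$, contrary to the choice of $U$.
\end{enumerate}
Each leaf of the forest, and each node with one child, thus yields a valley of depth $D$ that lies in its trace and shares no edge with the trace of a child. These valleys are edge-disjoint. At least half of the nodes of a forest have at most one child, so $|U|\le2\nu(D)$.
\end{proof}

For $Z_2$ we charge the guards themselves. We first show that no guard is charged too often.

\begin{lemma}\label{lem:multiplicity}
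Any point $y$ is a guard of $O(\log\mu)$ points of $Z_2$.
\end{lemma}

\begin{proof}
By symmetry, consider points $z,z'\in Z_2$ of which $y=p_t$ is a guard from below. Write $r,\lambda$ and $r',\lambda'$ for their parameters, with $r'\le r$.

We first show that $r\le2\mu r'$. Since $\rho_t(z')\le\lambda'$, some predecessor $x$ of $y$ is local to $z'$ and satisfies $f(y)<f(z')<f(x)\le f(y)+\lambda'$. By~\eqref{eq:cone}, $|xz'|\le2\lambda'$. Hence $|xz|\le6\lambda$, and $x$ is local to $z$. At time $t$, the point $y$ is the highest local point below $z$, so $x$ is above $z$. This gives $r/2\le\rho_t(z)\le\lambda'$. Thus only $O(\log\mu)$ values of $r$ occur.

Now let $r=r'$. We show that $|zz'|\le8r$, which completes the proof by Observation~\ref{obs:packing}. Suppose otherwise. As $|zz'|\le4\lambda$, the earlier of the two points is local to the later. By~\eqref{eq:cone} we may assume that $f(z')-f(z)>4r$. Note that
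\[f(y)<f(z)<f(z')\le f(y)+\lambda.\]
Let $F$ be the set of points of $P$ within distance $4\lambda$ of $y$ whose height is strictly between $f(z)$ and $f(z')$. If $z$ precedes $z'$, then $F$ contains $b(z)$; otherwise it contains $q(z')$. Neither $z$ nor $z'$ is late. So the earliest point $w$ of $F$ is among the first $\min\{h(z),h(z')\}$ points, and it is local to both $z$ and $z'$.

The point $w$ is higher than $y$ and below $z'$, so it comes after $y$. A point local to $z'$ with height in $[f(w),f(z'))$ is within distance $2\lambda$ of $z'$, by~\eqref{eq:cone}. It therefore belongs to $F$ and does not precede $w$. Hence $w$ is a guard of $z'$ from below. In the same way, a point local to $z$ with height in $(f(z),f(w)]$ belongs to $F$, so $w$ is a guard of $z$ from above.

Both guards are sharp. Thus the neighbors of $w$ at its insertion are both lower and higher than $w$, a contradiction.
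\end{proof}

\begin{lemma}\label{lem:Z2}
$\sum_{z\in Z_2}r(z)=O(L\log\mu/\mu)$.
\end{lemma}

\begin{proof}
By Observation~\ref{obs:guard}(a), $r(z)\le(2/\mu)\sum_y\Delta(y,z)$, where $y$ ranges over the guards of $z$. Inserting a sharp guard $y$ increases the variation of the tour by at least $2\Delta(y,z)$. All increases sum to at most $L$. By Lemma~\ref{lem:multiplicity}, each is counted $O(\log\mu)$ times.
\end{proof}

We combine Lemmas~\ref{lem:bin}, \ref{lem:Z1} and~\ref{lem:Z2} and sum over the $O(1)$ vectors $e$. The values $\delta$ of the exposed points sum to $O(L\log\mu/\mu)$. This is at most $L/4$ when $\mu$ is a large enough constant, completing the proof of Theorem~\ref{thm:exposed}.

\section{Analysis of the randomized incremental algorithm}\label{sec:random}

Now let the order be uniformly random. It remains to bound the expectations of $X$ and $Y$ in Corollary~\ref{cor:det}. We consider step $i\ge2$ and condition on the set $S$ of the first $i$ points.

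Following~\cite{JP}, a permutation $o=(\alpha_1,\dots,\alpha_i)$ of $S$ defines the \emph{group} $G(o)=\{o_1,\dots,o_i\}$, where
\[o_j=(\alpha_1,\dots,\alpha_{j-1},\alpha_{j+1},\dots,\alpha_i,\alpha_j).\]
In~\cite{JP}, the permutations are partitioned into such groups by means of Levenshtein's codes~\cite{Lev}. For us it is enough that every permutation lies in $G(o)$ for exactly $i$ permutations $o$. The expected contribution of step $i$ is therefore $1/i$ times the average total contribution of a group.

In the next lemma, all notions refer to the last point $\alpha_j$ of $o_j$, whose set of predecessors is $S\setminus\{\alpha_j\}$.

\begin{lemma}\label{lem:group}
\begin{enumerate}[(a)]\itemsep=0pt
\item In every group, the gaps of the regular points sum to $O(1)$.
\item In every group, the values $\delta$ of the one-sided points sum to $O(1/N)$.
\item On average over the groups, the values $\delta$ of the late points sum to $O(1/N)$.
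\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $H$ be the greedy $(1+\varepsilon)$-spanner of $S$, for some fixed $\varepsilon<1$. Its length is $O(1)$, by Theorem~\ref{thm:spanner}. Let $z=\alpha_j$ be regular, with gap $g$. Once the pair $z\,b(z)$ has been scanned, $H$ contains a simple path from $z$ to $b(z)$ of length at most $2g$, whose edges have length at most $g$. All its vertices other than $z$ lie in $W(z)$.

Let $xx'$ be the first edge of this path that ends on the far side. Then $|zx'|\ge g$. If $x\ne z$, the angle $xzx'$ is obtuse and $|xx'|>g$, which is impossible. So $z$ is incident to an edge of $H$ of length $g$. The gaps thus sum to at most twice the length of $H$.

(b) Fix a scale $k$ with $2^k\le1/A$. A set of diameter at most $B2^k$ contains at most two one-sided points of scale $k$. Indeed, among three such points, each would have the other two on its near side, and the three angles of their triangle would be at most $1/100$. The curve $\Gamma$ splits into at most $2/(B2^k)$ arcs of length at most $B2^k$. So scale $k$ contributes at most $8/B$. There are $O(N)$ scales, and $B=N^2$.

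(c) Let $z\in S$ be regular when it is last. The points $q(z)$ and $b(z)$ are determined by $S$. For a uniformly random $o$, consider the member of $G(o)$ that ends in $z$. Its first $i-1$ points are in uniformly random order. By~\eqref{eq:horizon}, $z$ is late in it with probability at most $2/N$. Since $\delta(z)\le g(z)$, the claim follows from (a).
\end{proof}

In expectation, step $i$ contributes $O(1/i)$ to $X$ and $O(1/(iN))$ to $Y$. Hence $\E X=O(\log n)$ and $\E Y=O(1)$. By Corollary~\ref{cor:det} and the inequality $\E\sqrt X\le\sqrt{\E X}$, we obtain the upper bound.

\begin{theorem}\label{thm:upper}
For every fixed $d$ and every set of $n$ points in $\R^d$, random insertion produces a tour of expected length $O(\sqrt{\log n}\,\log\log n)\cdot\opt$.
\end{theorem}

\section{A lower bound in the plane}\label{sec:lower}

We first construct a multiset of points, and perturb it at the end. Let $K\ge10^4$ be an integer, and put $\theta=K^{-1/2}$ and $\gamma=\theta^2/25$.

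Consider a segment $ab$ of length $s$, in coordinates where $a=(0,0)$ and $b=(s,0)$. In this section, heights are second coordinates. The \emph{tent} of $ab$ is the isosceles triangle above $ab$ with base angles $\theta$. Its apex has height $H=(s/2)\tan\theta$. Let $J$ be the least integer such that $t=H(1+\gamma)^{-J}$ is at most $\theta^3s$. Then $J=O(K\log K)$, and $J$ does not depend on $s$.

For $|k|\le J$, let $z_k$ be the point of height $y_k=H(1+\gamma)^{-|k|}$ on the left leg if $k\le0$, and on the right leg if $k\ge0$. Consecutive points satisfy
\begin{equation}\label{eq:step}
|z_kz_{k+1}|=\frac{\gamma}{\sin\theta}\min\{y_k,y_{k+1}\}\le\frac\theta{20}\min\{y_k,y_{k+1}\}.
\end{equation}
Let $m$ be the point of $ab$ whose abscissa exceeds that of $z_{-J}$ by $t$.

\begin{definition}
The \emph{own points} of $ab$ are $m,z_{-J},\dots,z_J$, in this order; let $\kappa=2J+2$ be their number. The \emph{children} of $ab$ are the segments $z_kz_{k+1}$ whose endpoints have height at least $3t$.
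\end{definition}

The children have total length at least $s/\cos\theta-8t/\sin\theta\ge(1-10/K)s$.

Start with an equilateral triangle $a_0b_0c_0$ of side $1$. The segment $a_0b_0$ is the \emph{root} and has depth $0$. Apply the construction to the root and recursively to the children, for all segments of depth less than $K$. Let $P(ab)$ consist of the own points of $ab$ and of its descendants.

Let $\Diamond(ab)$ be the rhombus with diagonal $ab$ whose sides make the angle $2\theta$ with $ab$. A point of height $y$ on a leg is at distance at least $y$ from the boundary of $\Diamond(ab)$. By~\eqref{eq:step}, the rhombi of the children lie in the interior of $\Diamond(ab)$. By induction, so does $P(ab)$.

\begin{lemma}\label{lem:opt}
An optimal tour through all the points has length less than $8$.
\end{lemma}

\begin{proof}
Replace $ab$ by the two legs of its tent and the segment $z_{-J}m$, and recurse on the children. Each level multiplies the length by at most $1/\cos\theta+\sqrt2\,\theta^3\le1+1/K$. Together with $a_0c_0$, we get a connected graph of length less than $4$ that contains all the points. Traverse it twice.
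\end{proof}

We impose an order by repeating points. Let $R=16\kappa K$. The $i$th own point of a segment of depth $j$ gets $R^{(K-j)(\kappa+1)-i}$ copies. Each of $a_0,b_0,c_0$ gets $R^{K(\kappa+1)}$ copies. A point \emph{arrives} when its first copy is inserted. A segment $ab$ is \emph{orderly} if its own points arrive in their order, and before all other points of $P(ab)$.

\begin{lemma}\label{lem:orderly}
Each segment is orderly with probability at least $1-1/(8K)$. With probability at least $7/8$, the points $a_0,b_0,c_0$ arrive first. The total number $n_K$ of copies satisfies $\log n_K=O(K^2\log^2K)$.
\end{lemma}

\begin{proof}
Let $ab$ have depth $j$, and put $x=(K-j)(\kappa+1)$. We claim that $P(ab)$ has at most $2R^{x-1}$ copies. By induction, the children account for at most $2\kappa R^{x-\kappa-2}\le R^{x-\kappa-1}$ copies, and the claim follows by summing a geometric series.

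By the same sum, the points of $P(ab)$ that should come after the $i$th own point have at most $2/R$ times as many copies as this point. So one of them arrives before it with probability at most $2/R$. A union bound over $i$ gives the first statement. Likewise, the second fails with probability at most $6/R$. Finally, $n_K\le4R^{K(\kappa+1)}$.
\end{proof}

Call an insertion \emph{void} if the point coincides with an endpoint of the edge that it enters. This only adds an edge of length zero. Inserting $z$ into a zero-length edge at $w$ costs $2|zw|$. We omit zero-length edges when we list a path. A repeated copy is inserted at cost zero, so its insertion is void unless the point lies in the relative interior of an edge.

\begin{definition}
A segment $ab$ is \emph{isolated} if the following holds. Just before the first point of $P(ab)$ arrives, the tour has an edge $ab$. From then on, a non-void insertion enters the path that arises from this edge if and only if the point belongs to $P(ab)$.
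\end{definition}

For an isolated segment we only need to compare edges of its own path. We use the following formula. If $u,v$ lie on the base and $z$ has height $y>0$, then
\begin{equation}\label{eq:tan}
c(z;uv)=y\big(\tan(\varphi_u/2)+\tan(\varphi_v/2)\big),
\end{equation}
where $\varphi_u,\varphi_v$ are the angles of the triangle $uvz$ at $u$ and $v$. A point $z$ on a leg is seen from $m$ or from $b$ at an angle of at least $\theta$. Hence $c(z;mb)\ge\theta y/2$.

\begin{lemma}\label{lem:tent}
Let $ab$ be isolated and orderly. Once its own points have arrived, its path is $a,z_{-J},\dots,z_J,m,b$.
\end{lemma}

\begin{proof}
First, $m$ splits $ab$. By~\eqref{eq:tan}, the point $z_{-J}$ costs $t(\tan(\theta/2)+\tan(\pi/8))<t$ in $am$. It costs at least $t\tan(3\pi/8)>2t$ in $mb$, and at least $2t$ in a zero-length edge. So it enters $am$.

Suppose the path is $a,z_{-J},\dots,z_k,m,b$. No vertex is interior to one of its edges, so repeated copies are void. Let $z=z_{k+1}$ and $\delta=|z_kz|$. The edge $z_km$ costs less than $2\delta$, because $m$ is not on the line $z_kz$. We show that every other edge costs more than $z_km$.

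The edge $mb$ costs at least $10\delta$, by~\eqref{eq:step}. Zero-length edges cost at least $2\delta$, and so do the edges on the same leg as $z$. There remains the case where $k\ge0$ and the edge $uv$ lies on the left leg, with $v$ nearer to the apex. Its cost is at least $|zv|(1+\cos2\theta)$. Unless $k=0$ and $v=z_0$, we have $|zv|\ge2\delta\cos\theta$, and the cost exceeds $2\delta$.

Finally, let $k=0$. Consider an edge $xz_0$ of length $\ell$, such that the path $x,z_0,z$ turns by the angle $\psi$ at $z_0$. Its cost is
\[\delta+\sqrt{\ell^2+2\ell\delta\cos\psi+\delta^2}-\ell.\]
This is strictly decreasing in $\psi$ and non-increasing in $\ell$. Both $\psi$ and $\ell$ are larger for $x=m$ than for $x=z_{-1}$. So $z$ enters $z_km$ in all cases.
\end{proof}

\begin{lemma}\label{lem:isolated}
Let $ab$ be isolated and orderly. Then $mb$ is an edge of the final tour, and all children of $ab$ of depth less than $K$ are isolated. If $a_0,b_0,c_0$ arrive first, the root is isolated.
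\end{lemma}

\begin{proof}
We use induction over the insertions that follow Lemma~\ref{lem:tent}. Assume that so far each point of $P(a'b')$, for each child $a'b'$, has entered the path of that child, and that all other insertions into the path of $ab$ were void. Then the path of each child lies in its rhombus. The rhombus contains no own point of $ab$ except for two of its corners. Hence further copies of own points are void.

Let $z\in P(a'b')$ be inserted next. Put $\delta=|a'b'|$ and $D=\min\{|za'|,|zb'|\}$, so that $0<D\le\delta$. The path of $a'b'$ contains a point $z'$ with the same projection onto $a'b'$ as $z$. Both points lie in $\Diamond(a'b')$, so $|zz'|\le2D\tan2\theta$. The edge through $z'$ thus costs at most $2|zz'|\le D/10$. We show that all edges outside this path cost more.
\begin{enumerate}
\item Let $uv$ be an edge on a leg or in the rhombus of another child, possibly of length zero. Say it comes before $a'b'$; the other case is symmetric. Each of $u,v$ is joined to $z$, through $a'$, by a polygonal line whose directions are within $3\theta$ of the positive $x$-axis. So the angle $uzv$ is acute, and $|zu|,|zv|\ge D\cos3\theta$. It follows that $c(z;uv)\ge(2-\sqrt2)\min\{|zu|,|zv|\}>D/2$.

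\item Consider the edges $mb$ and $z_Jm$. Let $y\ge3t$ be the height of $a'$. We know that $c(a';mb)\ge\theta y/2$. To bound $c(a';z_Jm)$, compare each of the three segments with its horizontal projection. If $a'$ is on the left leg, $ma'$ exceeds its projection by at least $y\tan(\theta/2)$. Otherwise, $a'z_J$ exceeds its projection by $(y-t)\tan(\theta/2)\ge\theta y/3$. The segment $mz_J$ exceeds its projection by at most $t^2/s\le\theta y/12$.

So both edges cost at least $\theta y/4\ge5\delta$ for $a'$. As $|za'|\le\delta$, they cost at least $3\delta$ for $z$. Zero-length edges at $m$ or $b$ cost at least $2(y-\delta)>3\delta$.
\end{enumerate}
This completes the induction.

For the root, the tour is initially the triangle $a_0b_0c_0$, and the same induction applies. A point $z\in\Diamond(a_0b_0)$ costs at least $|za_0|(1-\cos(\pi/3-2\theta))>|za_0|/3$ in $a_0c_0$, and similarly in $b_0c_0$. Zero-length edges at the three corners cost at least $2\min\{|za_0|,|zb_0|\}$.
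\end{proof}

We can now state the lower bound.

\begin{theorem}\label{thm:lower}
For every sufficiently large $n$, there is a set of $n$ points in the plane on which random insertion produces a tour of expected length $\Omega(\sqrt{\log n}/\log\log n)\cdot\opt$, however ties are broken.
\end{theorem}

\begin{proof}
Take the largest $K$ with $n_K\le n$. By Lemma~\ref{lem:orderly}, $K=\Omega(\sqrt{\log n}/\log\log n)$. Add $n-n_K$ copies of $c_0$, which does not weaken the probability bounds.

Fix a segment $ab$ of depth less than $K$. With probability at least $3/4$, the points $a_0,b_0,c_0$ arrive first, and $ab$ and all its ancestors are orderly. By Lemma~\ref{lem:isolated}, the final tour then contains the edge $mb$ of this segment, whose length is at least $|ab|/2$. These edges are different for different segments. At each of the $K$ depths, the segments have total length at least $(1-10/K)^K=\Omega(1)$. So the expected length of the tour is $\Omega(K)$, while $\opt<8$.

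Finally, move the copies to distinct positions within distance $\eta$ of the original ones. There are finitely many comparisons between insertion costs, and for small $\eta$ every strict inequality is preserved. Every run on the perturbed set is then a run on the multiset, with some way of breaking ties. All tour lengths change by $O(n\eta)$, so the bound carries over.
\end{proof}

\section{Concluding remarks}

We showed that the worst-case expected approximation ratio of random insertion is $(\log n)^{1/2+o(1)}$ in every fixed dimension $d\ge2$. The upper bound rests on an inequality that holds for every order (Corollary~\ref{cor:det}). Randomness enters only through the sums over groups in Lemma~\ref{lem:group}.

Our two bounds still differ by a factor $O((\log\log n)^2)$, and we have not determined the exact power of $\log\log n$. In the upper bound, this factor comes from the number of scales in a window. In the lower bound, it comes from the geometric spacing on a tent and from the multiplicities needed to keep segments orderly. The proof of the upper bound also relies on Euclidean geometry in fixed dimension, and makes no claim about general metric spaces.

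\end{document}
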